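\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{xpar}[theorem]{}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\sO{\mathcal{O}}
\newcommand\sF{\mathcal{F}}
\newcommand\sP{\mathcal{P}}
\newcommand\J{\mathfrak{J}}
\newcommand\dd{\mathrm{d}}
\newcommand\Cl{\mathrm{N}}
\newcommand\Ch{\mathrm{C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Flat families and the Chow scheme]
{Flat families, Waring's identity and the Chow scheme}
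\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, Ang\'eniol's Chow scheme parameterizes local Hodge
classes whose traces on differential forms satisfy Waring's identity. We show
that the class of a flat family satisfies this identity in dimension at most
two, but not in general: it fails for an infinitesimal deformation of a sixfold
of degree four in $\PP^9$. Hence there is no Hilbert--Chow morphism to this
scheme, and it differs from the Chow functor defined by divided powers. We then
replace Waring's identity with the differential identities of commuting
matrices. The result is a projective Chow scheme which receives the Hilbert and
Quot schemes, and on which sums, products, push-forward and proper
intersections of cycles are morphisms.
\end{abstract}

\maketitle

\section*{Introduction}

A scheme of cycles should meet two demands over every base, reduced or not. A
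flat family of subschemes should determine a family of cycles, and it should be
possible to multiply, push forward and intersect families of cycles. For zero
cycles the space of divided powers $\Gamma^n(X)$ of Rydh~\cite{RydI} is such a
scheme. In dimension $r$ one follows Barlet~\cite{Barlet}: a cycle is projected
onto a smooth $B$ of dimension $r$ and regarded as a family of zero cycles
parameterized by $B$.

In characteristic zero, Ang\'eniol~\cite{Ang} records all these projections in
a single class $c\in H^p_Z(X_T,\Omega^p_{X_T/T})$, where $p$ is the
codimension. Every projection turns $c$ into a trace $\theta$ on differential
forms. A closed class is a \emph{Chow class} if these traces satisfy
\emph{Waring's identity} $P_{n+1}=0$, where $n=\theta(1)$ and
\[
P_j(\omega_1,\dots,\omega_j)=\sum_{\sigma\in\mathfrak{S}_j}\pm\sgn(\sigma)
\prod_{(i_1\cdots i_l)}\theta(\omega_{i_1}\wedge\dots\wedge\omega_{i_l}).
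\]
Here the $\omega_i$ are forms of arbitrary degrees, the product is over the
cycles of $\sigma$, and $\pm$ is the Koszul sign. This is the identity
satisfied by a sum of $n$ algebra homomorphisms. We use the term Chow class in
exactly this sense; the conditions on the support in~\cite{Ang} play no role
below.

Rydh~\cite{RydIV} defines a Chow functor directly in terms of the families of
zero cycles. It receives the Hilbert functor and, in characteristic zero, it
contains Ang\'eniol's functor. He shows that the two agree over reduced bases,
for multiplicity-free cycles and for Weil divisors, and leaves the general case
open. Our first result is that they do not agree, and that it is the first of
the two demands which Chow classes fail to meet.

\begin{theoremA}
Let $X$ be smooth of dimension $r+p$ in characteristic zero.
\begin{enumerate}
\item If $r\leq 2$, the class of every flat family of $r$-dimensional coherent
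sheaves on $X$ is a Chow class.
\item If $r\geq 3$ and $p\geq 2$, this is false for $X=\PP^{r+p}$.
\item If $r\geq 6$ and $p\geq 3$, there is a flat family of $r$-dimensional
Cohen--Macaulay subschemes of degree four in $\PP^{r+p}$, over an Artinian
base, whose families of zero cycles are not induced by any Chow class.
\end{enumerate}
\end{theoremA}

In the range of (iii) there is thus no Hilbert--Chow morphism to Ang\'eniol's
scheme, that is, none which is compatible with the zero cycles of projections,
and its inclusion in Rydh's functor is strict. Our second result is that both
demands can nevertheless be met.

\begin{theoremB}
For every smooth variety $X$ in characteristic zero there is a functor
$\Ch_r(X)$ of \emph{effective classes} with the following properties.
\begin{enumerate}
\item The class of a flat family of coherent sheaves of dimension at most $r$
is effective.
\item Effective classes are stable under sums, exterior products, proper
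push-forward, and every pull-back under which the support keeps its
codimension. In particular they are stable under proper intersections.
\item If $X$ is projective, $\Ch_r(X)$ is represented by a disjoint union of
projective schemes, one for each degree, whose closed points are the effective
$r$-cycles.
\item $\Ch_0(X)=\coprod_n\Gamma^n(X)$, and $\Ch_{\dim X-1}(X)$ is the functor
of relative effective Cartier divisors. If $X$ is projective, the Hilbert
scheme of smooth subschemes of pure dimension $r$ is open in $\Ch_r(X)$.
\end{enumerate}
\end{theoremB}

\subsection*{The counterexamples}
Over a suitable Artinian ring there are linear forms $m_1,\dots,m_s$ such that
all products $m_im_j$ vanish although $m_1\,\dd m_2\cdots\dd m_s$ does not.
Matrices with such entries commute, and structure constants of this kind are
associative. Traces of functions regard such a family as a first-order
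deformation. Traces of forms, such as Mumford's form $\theta(\dd x_1\dd x_2)$
from~\cite{Mum}, see high exterior powers of the Zariski tangent space. This is
carried out in~\S\ref{S:waring}.

\subsection*{Effective classes}
In~\S\ref{S:effective} we impose on $\theta$ all the polynomial differential
equations which hold for modules that are free of rank $n$ over $B$. The main
point is Theorem~\eqref{T:one}: this condition can be tested on a single
projection, and equally well at the generic points of the fibers. The first
description shows that it is a closed condition, which gives representability
in~\S\ref{S:rep}. The second shows that it is preserved by the operations.

\subsection*{Relation with earlier work}
The use of local Hodge classes and their traces is Ang\'eniol's, and the class
of a sheaf is that of Ang\'eniol and Lejeune-Jalabert~\cite{ALJ}. The matrix
formulas in Lemma~\eqref{L:matrices} are known, see~\cite{Lip}, and uniqueness
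statements such as Lemma~\eqref{L:unique} go back to~\cite{Ang,RydIV}; we
include short proofs. For the equivalence between traces and multiplicative
laws we refer to Baranovsky~\cite{Bar}. Koll\'ar~\cite{Kol} uses Chow forms to
put a scheme structure on the space of geometrically reduced cycles. The
examples of Theorem~A are multiple cycles and lie outside that space.

\subsection*{What is not proved}
We work only in characteristic zero and with a smooth ambient variety. For
sheaves the bound $r\leq 2$ is sharp, but for subschemes of dimension $3$, $4$
and $5$ we do not know whether Waring's identity holds. We do not give
generators for the ideal of identities.

\subsection*{Notation and conventions}
The ground field $k$ is algebraically closed of characteristic zero, and base
schemes $T$ are of finite type over $k$. An \emph{Artinian point} of $T$ is a
morphism $\Spec(A)\to T$ with $A$ local and finite over $k$. Forms are relative
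to the base, and we often omit the sign $\wedge$. We write
$y=(y_1,\dots,y_r)$ and $x=(x_1,\dots,x_p)$. Signs are normalized so that the
trace of the class of a section is restriction to that section.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Classes and their traces}

\subsection{Classes with supports}

Let $X$ be smooth and separated of dimension $r+p$.

\begin{definition}
A \emph{support} is a closed subset $Z\subseteq X_T$ whose fibers over $T$ have
dimension at most $r$. A \emph{class} is an element of
\[
\Cl_r(X)(T)=\varinjlim_Z H^p_Z(X_T,\Omega^p_{X_T/T}).
\]
We use the same terms on schemes that are \'etale over $X_T$.
\end{definition}

A vector bundle on $X_T$ has depth at least $p$ along a support. Hence the
transition maps are injective, and classes are local in the \'etale topology.

\begin{lemma}\label{L:detect}
A class is zero if, over every Artinian point of $T$, it vanishes at the
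generic points of the $r$-dimensional components of its support.
\end{lemma}
\begin{proof}
Near a closed point of $Z$ choose $f_1,\dots,f_p$ which vanish on $Z$ and form
a regular sequence on the fiber. Then $H^p_Z(\Omega^p)$ embeds in
$\varinjlim_m\Omega^p/(f_1^m,\dots,f_p^m)$. The transition maps of this system
are injective, also after base change. By Krull's intersection theorem we may
thus assume that $T$ is Artinian. A class whose support has dimension less than
$r$ is then zero by depth.
\end{proof}

\begin{xpar}[Operations and traces]\label{X:ops}
Hodge cohomology with supports has exterior products, pull-backs, and Gysin
maps $g_*$ for morphisms that are proper on the support. They commute with base
change in $T$, and on fundamental classes they induce the usual operations on
cycles~\cite{RD,Ang,CR}.

A \emph{projection} of a class $c$ is a smooth $T$-morphism
$\varphi\colon U\to B$, with $U$ \'etale over $X_T$ and $B$ \'etale over
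$\A^r_T$, such that the inverse image of the support in $U$ is finite over $B$.
Its \emph{trace} is
\[
\theta_c(\omega)=\varphi_*(\omega\wedge c).
\]
It takes $q$-forms on $U$ to $q$-forms on $B$ and is $\Omega^\bullet_B$-linear.
By transitivity of Gysin maps and the projection formula,
$\theta_{g_*c}=\theta_c\circ g^*$ for compatible projections.

If $U=B\times\A^p$ we speak of a \emph{chart}. Locally on $B$ the support is
then contained in the zero set of monic polynomials
$\chi_1(x_1),\dots,\chi_p(x_p)$, and $\varphi_*$ is the iterated residue in
$x$. On a chart, $\theta_c$ determines $c$.
\end{xpar}

\begin{xpar}[Existence of charts]\label{X:chart}
Let $(y,x)$ be \'etale coordinates on $X_T$ at a closed point $z\in Z$, and
assume that $z$ is isolated in its fiber of $y|_Z$. After passing to an \'etale
neighborhood $B$ of $y(z)$, an open part of $Z$ is finite over $B$ and has $z$
as its only point above $y(z)$~\cite[IV, 18.12.1]{EGA}. It is unramified over
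$B\times\A^p$, and hence is embedded there once $B$ is shrunk. By \'etale
excision, $c$ is identified on an \'etale neighborhood of $z$ with a class on
the chart $B\times\A^p$.
\end{xpar}

\subsection{Traces of commuting matrices}

\begin{xpar}[The class of a sheaf]\label{X:ch}
Let $K$ be a perfect complex which is acyclic outside a closed set $Z$. The
normalized trace of the $p$th power of its Atiyah class is an element
$\ch_p(K)\in H^p_Z(\Omega^p)$, see~\cite{ALJ,BF}. These classes are closed, they
commute with pull-back, and they are additive and multiplicative like the
components of a Chern character. A function which acts as zero on $K$ kills
$\ch_p(K)$. If $K$ is given by a square matrix whose determinant $\delta$ is a
non-zero divisor, then $\ch_1(K)=\dd\delta/\delta$.

A $T$-flat coherent sheaf $\sF$ on $X_T$ is perfect. If its fibers have
dimension at most $r$, its \emph{class} is $\ch_p(\sF)\in\Cl_r(X)(T)$. For a
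flat subscheme this is the relative fundamental class.
\end{xpar}

Let $A\to O$ be any homomorphism of $k$-algebras and let $M=(M_1,\dots,M_p)$ be
commuting $n\times n$ matrices over $O$. We also write $M$ for the
corresponding $O[x]$-module, which is resolved by the Koszul complex of the
$x_i-M_i$ on $O[x]^n$. Put
\[
\theta_M\colon\Omega^\bullet_{O[x]/A}\to\Omega^\bullet_{O/A},\qquad
\theta_M(\omega)=\Res\bigl(\omega\wedge\ch_p(M)\bigr).
\]

\begin{lemma}\label{L:matrices}
The trace $\theta_M$ has the following properties.
\begin{enumerate}
\item It is natural in $A\to O$, depends only on the module $M$, is additive,
and commutes with $\dd$. If $h(M)=0$ then $\theta_M(h\omega)=0$.
\item For the tuple $M\otimes M'=(M_i\otimes1,1\otimes M'_j)$ we have
$\theta_{M\otimes M'}(\omega\omega')=\theta_M(\omega)\theta_{M'}(\omega')$.
\item If $g\colon\A^p_O\to\A^{p'}_O$ is a morphism over $O$, then
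$\theta_{g(M)}=\theta_M\circ g^*$.
\item If $f,g,h\in O[x]$ act by the matrices $F,G,H$, then
\begin{gather*}
\theta_M(f)=\tr F,\qquad \theta_M(f\,\dd g)=\tr(F\,\dd G),\\
\theta_M(f\,\dd g\,\dd h)=
\tfrac12\tr\bigl(F(\dd G\,\dd H-\dd H\,\dd G)\bigr).
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from~\eqref{X:ch}, as $\ch_i(M)=0$ for $i<p$ by
depth.

(iii) The map $g$ is the composition of $x\mapsto(x,0)$, the automorphism
$(x,x')\mapsto(x,x'+g(x))$, and a coordinate projection. For the first map the
claim is a case of (ii). For an automorphism it holds because $\ch$ and $\Res$
are intrinsic. For a projection, let $\omega$ be a form which does not involve
$x'$ and let $t$ be a variable over $A$. Then
$\theta_{(M,tM')}(\omega)=\theta_{(M,M')}(\omega)$ after inverting $t$, by the
case of an automorphism, and hence also before. Now put $t=0$.

(iv) By (iii) we can assume that $f,g,h$ are coordinates, and then that $A=k$
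and that $O$ is the coordinate ring of the scheme of commuting matrices. The
form in question is invariant under conjugation and has degree one in each
matrix. As $\mathrm{GL}_n$ is linearly reductive, it is a polynomial in traces
of words in the matrices and their differentials~\cite{Pro}. Take such an
expression for matrices of size $3n$. Padding with zeros, it is valid for all
smaller sizes. Applying it to $M^{\oplus j}$ for $j=1,2,3$ and using additivity,
we see that the products of two or three traces can be dropped.

The first two formulas now follow by comparing coefficients for $1\times1$
matrices. For the third, differentiate $[F,G]=0$ to get
\begin{equation}\label{E:sym}
[F,\dd G]=[G,\dd F].
\end{equation}
Thus $\Psi=\tr\bigl(F(\dd G\,\dd H+\dd H\,\dd G)\bigr)=\tr([F,\dd G]\dd H)$ is
symmetric in $F,G,H$. The single traces are spanned by $\Psi$ and the three
cyclic permutations of the asserted expression. The case of $1\times1$ matrices
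determines the coefficients of the latter, and $\Psi$ does not contribute since
$f\,\dd g\,\dd h$ is alternating in $g$ and $h$.
\end{proof}

\subsection{Germs}

Over power series rings we use continuous forms.

\begin{definition}\label{D:germ}
A \emph{formal trace} over a $k$-algebra $A$ is an
$\Omega^\bullet_{A[[y]]}$-linear map
$\theta\colon\Omega^\bullet_{A[[y]][x]}\to\Omega^\bullet_{A[[y]]}$ of degree
zero. Its \emph{coefficients} are the coefficients of $y^\beta\dd y_J$ in the
forms $\theta(x^\alpha\dd x_I)$. Such a coefficient has \emph{weight}
$|\alpha|+|I|$. A \emph{germ} is an element of
$H^p_{(x)}\bigl(\Omega^p_{A[[y,x]]}\bigr)$.
\end{definition}

A germ is a finite sum of terms
$a(y)\,x_1^{-\alpha_1-1}\cdots x_p^{-\alpha_p-1}\dd x_I\dd y_J$. The residue
therefore identifies germs with the formal traces that vanish in large weights.

Let $c$ be a class over an Artinian point $\Spec(A)$. Its support $Z$ is a
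closed subset of $X$, to which we give the reduced structure. At a closed point
$z$ where $Z$ is smooth of dimension $r$, choose coordinates $(y,x)$ on $X$ with
$Z=\{x=0\}$. Then $c$ has a germ at $z$, and its trace is the expansion of the
trace on a chart.

\begin{lemma}\label{L:unique}
Let $c$ be a closed germ. If its trace vanishes on functions for all the
projections $y+sx$, where $s$ is an $r\times p$ matrix over $k$, then $c=0$.
\end{lemma}
\begin{proof}
The germs satisfying the hypothesis form a vector space $K$ which is stable
under the shears $y\mapsto y+sx$. The transform of a germ is polynomial in $s$,
so $K$ is stable under the Lie derivative $L_v$ along
$v=x_i\,\partial/\partial y_j$. Let $\iota_j$ be contraction with
$\partial/\partial y_j$. For $c\in K$ we have $L_vc=\dd(x_i\iota_jc)$, and so
for $\omega\in\Omega^q_{k[x]}$
\[
\theta_{L_vc}(\omega)=\pm\,\dd\iota_j\theta_c(x_i\omega)
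\pm\iota_j\theta_c(x_i\,\dd\omega).
\]
Assume that the traces of all elements of $K$ vanish on $q$-forms. The formula,
for all $j$, gives $\theta_c(x_i\,\dd\omega)=0$. Also
$\theta_c(\dd(x_i\omega))=\dd\theta_c(x_i\omega)=0$. Hence
$\theta_c(\dd x_i\wedge\omega)=0$, and the traces vanish on $(q+1)$-forms.
\end{proof}

\section{Waring's identity}\label{S:waring}

In this section we prove Theorem A.

\subsection{Forms of degree at most two}

\begin{proposition}\label{P:low}
If $M$ is a tuple of commuting $n\times n$ matrices, then $\theta_M$ satisfies
$P_{n+1}(\omega_1,\dots,\omega_{n+1})=0$ whenever $\sum_i\deg\omega_i\leq2$.
\end{proposition}
\begin{proof}
We can assume that each $\omega_i$ is of the form $f$, $f\,\dd g$ or
$f\,\dd g\,\dd h$. Attach to it the matrix of forms
\[
F,\qquad \tfrac12(F\,\dd G+\dd G\,F)\qquad\text{or}\qquad
\tfrac12F(\dd G\,\dd H-\dd H\,\dd G).
\]
Any $n+1$ matrices of size $n$ satisfy the polarized Cayley--Hamilton
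identity~\cite{Pro}, which is $P_{n+1}=0$ with the matrix trace in place of
$\theta$. It is thus enough to show, for each subset of the $\omega_i$, that
the trace of the product of the attached matrices, averaged with Koszul signs
over the cyclic orders, is $\theta_M$ of the product of the forms.

If at most one form in the subset has positive degree, this is
Lemma~\eqref{L:matrices}(iv). Otherwise there are two $1$-forms, and the average
is a mean of expressions
$\frac12\tr(E\,\dd G\,E'\,\dd H+E'\,\dd G\,E\,\dd H)$, where $EE'$ is the
product of all the undifferentiated factors. Such an expression differs from
$\frac12\tr\bigl(EE'(\dd G\,\dd H-\dd H\,\dd G)\bigr)$ by half of
\[
Q(E,E',G,H)=\tr\bigl([E,[E',\dd G]]\,\dd H\bigr).
\]
By~\eqref{E:sym}, $Q$ is symmetric in $E'$ and $G$. Moving the two commuting
brackets to the other factor shows that it is alternating in $G$ and $H$. Hence
$Q=0$.
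\end{proof}

\begin{proof}[Proof of Theorem A\textup{(i)}]
Let $\sF$ be a flat family and $\varphi\colon U\to B$ a projection. The
vanishing of a form on $B$ can be checked over Artinian points of $T$, and
there near a general point $b$ of each component of $B$. Near $b$ the sheaf
$\varphi_*\sF$ is free, by the fiberwise criterion for flatness. The
charts~\eqref{X:chart} at the points above $b$ can be translated in the
$x$-direction and assembled into one chart. The trace is then of the form
$\theta_M$. As $\Omega^q_B=0$ for $q>2$, Proposition~\eqref{P:low} gives
Waring's identity.
\end{proof}

\subsection{Counterexamples}

Let $y_0,\dots,y_r,x_1,\dots,x_p$ be homogeneous coordinates on $\PP^{r+p}$. All
traces below are taken on the chart $y_0=1$.

\begin{lemma}\label{L:forms}
Let $r\geq s-1$. There is a local Artinian $k$-algebra $A$ and linear forms
$m_1,\dots,m_s\in A[y_0,\dots,y_r]$ such that $m_im_j=0$ for all $i,j$, and such
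that on the chart $y_0=1$ the form $m_{i_1}\dd m_{i_2}\cdots\dd m_{i_s}$ is
alternating in all $s$ indices and is non-zero when they are distinct.
\end{lemma}
\begin{proof}
Let $A$ be the even part of the exterior algebra on generators
$\eta_1,\dots,\eta_s$ and $\zeta_1,\dots,\zeta_s$. Put
$\eta=\eta_1y_0+\dots+\eta_sy_{s-1}$ and $m_i=\eta\zeta_i$. Then $m_im_j=0$
because $\eta^2=0$. Differentiating gives $m_i\,\dd m_j=-m_j\,\dd m_i$, so the
form is alternating. At the origin of the chart
\[
m_1\,\dd m_2\cdots\dd m_s=
(s-1)!\;\eta_1\zeta_1\cdots\eta_s\zeta_s\;\dd y_1\cdots\dd y_{s-1}\neq0.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem A\textup{(ii)}]
Take $s=4$ and let $x_1,x_2$ act on $A[y_0,\dots,y_r]^2$ by
\[
M_1=\begin{pmatrix}0&m_1\\m_3&0\end{pmatrix},\qquad
M_2=\begin{pmatrix}0&m_4\\m_2&0\end{pmatrix},
\]
and the other $x_i$ by zero. The matrices commute since their products vanish.
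This graded module defines an $A$-flat sheaf with $\theta(1)=2$. Put
$\omega=\dd x_1\dd x_2$. By Lemma~\eqref{L:matrices} we have $\theta(x_i)=0$,
$\theta(\dd x_i)=0$ and
\[
\theta(\omega)=\dd m_1\dd m_2+\dd m_3\dd m_4,\qquad
\theta(x_2\,\dd x_1)=m_2\,\dd m_1+m_4\,\dd m_3.
\]
As $\omega\,\dd x_1=0$, we get
\[
P_3(\omega,\dd x_1,x_2)=-\theta(\omega)\,\theta(x_2\,\dd x_1)
=2\,m_1\,\dd m_2\,\dd m_3\,\dd m_4\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem A\textup{(iii)}]
Take $s=7$ and let $Z\subset\PP^{r+p}_A$ be given by $x_i=0$ for $i>3$ and
\begin{align*}
x_1^2&=-m_6x_1+m_4x_2, & x_2^2&=m_5x_1-m_7x_2, & x_3^2&=0,\\
x_2x_3&=m_1x_1+m_7x_3, & x_1x_3&=m_2x_2+m_6x_3, & x_1x_2&=m_3x_3.
\end{align*}
These equations define a commutative multiplication on the free
$A[y_0,\dots,y_r]$-module with basis $1,x_1,x_2,x_3$. It is associative, since
every product $(x_ix_j)x_l$ is zero. So $Z$ is finite and flat of degree four
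over $\PP^r_A$. In particular it is flat over $A$, and its closed fiber is
Cohen--Macaulay.

The matrices of $x_1,x_2,x_3$ map the module into the span of $x_1,x_2,x_3$, so
traces of words in them can be computed on this span. There they are
\[
\begin{pmatrix}-m_6&0&0\\m_4&0&m_2\\0&m_3&m_6\end{pmatrix},\qquad
\begin{pmatrix}0&m_5&m_1\\0&-m_7&0\\m_3&0&m_7\end{pmatrix},\qquad
\begin{pmatrix}0&m_1&0\\m_2&0&0\\m_6&m_7&0\end{pmatrix}.
\]
Put $\omega=\dd x_1\dd x_2$ again. Lemma~\eqref{L:matrices} gives
$\theta(x_i)=0$, $\theta(\dd x_i)=0$ and
\begin{align*}
\theta(\omega)&=\dd m_4\dd m_5+\dd m_6\dd m_7,\\
\theta(x_3\omega)&=\tfrac12(m_1\,\dd m_2\dd m_3-m_2\,\dd m_1\dd m_3)+\cdots,
\end{align*}
where each omitted term involves one of $m_4,\dots,m_7$.

Consider $P_5(\omega,\omega,\dd x_1,\dd x_2,x_3)$. A permutation contributes
only if it fixes none of the last three entries, and if no cycle contains an
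$\omega$ together with the other $\omega$, with $\dd x_1$ or with $\dd x_2$.
There are four such permutations. Two are the $3$-cycles on the last three
entries. The other two exchange $\dd x_1$ with $\dd x_2$ and $x_3$ with one of
the $\omega$'s. All four are even, and by Lemma~\eqref{L:forms}
\[
P_5(\omega,\omega,\dd x_1,\dd x_2,x_3)=4\,\theta(\omega)^2\,\theta(x_3\omega)
=8\,m_1\,\dd m_2\cdots\dd m_7\neq0.
\]
Thus $\ch_p(\sO_Z)$ is not a Chow class. By Lemmas~\eqref{L:unique}
and~\eqref{L:detect}, it is the only closed class supported on $Z$ whose trace
on functions is, for every projection, the trace of $\sO_Z$.
\end{proof}

\section{Effective classes}\label{S:effective}

\subsection{The identities of commuting matrices}

\begin{definition}
Let $\sP$ be the polynomial ring over $k$ with one variable for each
coefficient in Definition~\eqref{D:germ}, so that a formal trace over $A$ is a
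homomorphism $\sP\to A$. Let $R_n$ be the $k$-algebra which carries the
universal tuple $M$ of commuting $n\times n$ matrices over $R_n[[y]]$. The
\emph{ideal of identities} $\J_n$ is the kernel of $\theta_M\colon\sP\to R_n$. A
formal trace, or a germ, has \emph{rank $n$} if it vanishes on $\J_n$.
\end{definition}

\begin{xpar}[Some identities]\label{X:ids}
A formal trace of rank $n$ need not come from matrices, but it satisfies every
polynomial equation which holds for all $\theta_M$. Thus $\theta(1)=n$, the
trace commutes with $\dd$, and Waring's identity holds for functions. For a
linear form $f$ in $x$, let $\chi_f$ be the monic polynomial of degree $n$ whose
roots have the power sums $\theta(f),\dots,\theta(f^n)$. Then
\begin{equation}\label{E:CH}
\theta\bigl(\chi_f(f)\,\omega\bigr)=0\quad\text{for all $\omega$},
\end{equation}
by the Cayley--Hamilton theorem and Lemma~\eqref{L:matrices}(i).

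Replacing Taylor coefficients with the corresponding derivatives, we regard
$\Phi\in\sP$ as a differential polynomial. It then has a value
$\Phi(\theta)\in A[[y]]$ on a formal trace, and a value in $\Gamma(B,\sO_B)$ on
the trace of a chart. If $\Phi\in\J_n$ then $\Phi(\theta_M)=0$, as one sees by
translating $y$ by nilpotent constants. Hence $\Phi(\theta)=0$ in $A[[y]]$ for
every $\theta$ of rank $n$.
\end{xpar}

\begin{lemma}\label{L:formal}
If $\theta$ and $\theta'$ have ranks $n$ and $n'$, then their sum has rank
$n+n'$ and their exterior product has rank $nn'$. The rank is preserved by
linear changes of $x$, by translations $x\mapsto x+f(y)$ with
$f\in k[[y]]^p$, and by restriction to a coordinate subspace of the $y$-space.
\end{lemma}
\begin{proof}
Each operation is polynomial in the coefficients, and by
Lemma~\eqref{L:matrices} it takes traces of matrices to traces of matrices. For
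the operations on one trace this is all that is needed. For the sum and the
product we also use that $\sP/\J_n\otimes_k\sP/\J_{n'}\to R_n\otimes_kR_{n'}$ is
injective.
\end{proof}

Let $g\colon k[[y',x']]\to k[[y,x]]$ be a local homomorphism which maps $(x')$
into $(x)$ and induces an isomorphism $k[[y']]\to k[[y]]$. The numbers of
variables $x$ and $x'$ may differ. Then $(g(y'),x)$ is a system of coordinates.
We define the germ $g_*c$ by writing $c$ in these coordinates and composing its
trace with $g$. Changes of coordinates are a special case.

\begin{lemma}[Change of projection]\label{L:change}
If the germ $c$ has rank $n$, then so has $g_*c$.
\end{lemma}
\begin{proof}
Every coefficient of $g_*c$ is a $k$-linear combination of coefficients of $c$.
It may be infinite, but it has only finitely many terms of each weight. For
$\Phi\in\J_n$ we can therefore write $\Phi\circ g_*=\sum_{w\geq0}\Phi_w$ with
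$\Phi_w\in\sP$ homogeneous of weight $w$. On any germ this sum is finite, so it
is enough to show that $\Phi_w\in\J_n$.

Let $M$ be the universal tuple, put $R=R_n[t]/t^N$, and consider the tuple $tM$.
It is nilpotent and so defines a module over $R[[y,x]]$. The standard basis of
this module is also a basis over $R[[g(y')]]$, because this is true modulo $t$
and the module is flat over $k[t]/t^N$. Since $\ch_p$ does not depend on
coordinates, Lemma~\eqref{L:matrices}(iii) shows that $g_*\theta_{tM}$ is the
trace of a tuple of commuting $n\times n$ matrices. The coefficients of weight
$w$ of $\theta_{tM}$ are $t^w$ times those of $\theta_M$. Hence
\[
0=\Phi(g_*\theta_{tM})=\sum_{w<N}t^w\,\Phi_w(\theta_M)
\]
at $y=0$. As $N$ is arbitrary, every $\Phi_w$ lies in $\J_n$.
\end{proof}

Formal traces form a module over $A[[y]][x]$, with
$(h\theta)(\omega)=\theta(h\omega)$.

\begin{lemma}[Splitting]\label{L:split}
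Let $A$ be local Artinian with residue field $k$, and let
$\theta=\theta_1+\dots+\theta_s$ be a formal trace of rank $n$ over $A$. Assume
that $\theta_i$ is killed by a power of the ideal $(x-f_i(y))$, where
$f_i\in k[[y]]^p$ and the points $f_i(0)$ are distinct. Then each $\theta_i$ has
rank $n_i$ for some $n_i\geq0$.
\end{lemma}
\begin{proof}
After a linear change of $x$, the first coordinates $a_i$ of the points
$f_i(0)$ are distinct. By the Chinese remainder theorem each $\theta_i$ is a
multiple of $\theta$. It is thus killed by $\chi(x_1)$, where $\chi=\chi_{x_1}$,
by~\eqref{E:CH}. Hensel's lemma gives a monic factorization $\chi=\chi'\chi''$
over $A[[y]]$ such that $\chi'$ reduces to $(x_1-a_1)^m$ and $\chi''(a_1)$ is a
unit. Then $\chi'$ kills $\theta_1$ and $\chi''$ kills the other $\theta_i$.
Hence $\theta_1=e(x_1)\theta$, where $e$ is the polynomial of degree less than
$n$ which is $1$ modulo $\chi'$ and $0$ modulo $\chi''$.

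We repeat this construction universally. Let $\sP'$ be the \'etale
$\sP$-algebra which parameterizes the factorizations of $\chi|_{y=0}$ into
coprime monic factors of degrees $m$ and $n-m$. The factorization extends
uniquely over $\sP'[[y]]$. It gives a polynomial $e$ and a formal trace
$\theta'=e(x_1)\theta$ over $\sP'$, of which $\theta_1$ is a specialization.

Over $R'=R_n\otimes_\sP\sP'$ the idempotent $e(M_1)$ splits the universal
module. Locally on $\Spec(R')$ its image is free of rank $m$, and $\theta'$ is
the trace of this image by Lemma~\eqref{L:matrices}(i). So $\theta'$ maps $\J_m$
into the kernel of $\sP'\to R'$. As $\sP'$ is flat over $\sP$, this kernel is
$\J_n\sP'$. It follows that $\theta_1$ has rank $m$.
\end{proof}

\subsection{The functor $\Ch_r(X)$}

\begin{definition}
A class over an Artinian point is \emph{effective} if every $r$-dimensional
component $V$ of its support contains a smooth closed point of the support at
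which the germ has rank $n_V$ for some $n_V\geq0$. A class over $T$ is
\emph{effective} if it is so over every Artinian point of $T$. We let
$\Ch_r(X)\subseteq\Cl_r(X)$ be the subfunctor of effective classes.
\end{definition}

By Lemma~\eqref{L:change} the condition does not depend on the coordinates. Nor
does it depend on the point of $V$: by~\eqref{X:ids} it says that certain
regular functions on a chart vanish, and $V$ is irreducible. Rank zero means
that the germ is zero, so the choice of support is also immaterial.

\begin{theorem}\label{T:one}
A class $c$ on a chart $B\times\A^p$ is effective if and only if, locally on
$B$, there is an integer $n\geq0$ such that $\Phi(\theta_c)=0$ for all
$\Phi\in\J_n$.
\end{theorem}
\begin{proof}
First let $T$ be an Artinian point. The identities can be checked in the
completion at one general closed point of each component of $B$. Over such a
point the support is a disjoint union of graphs $x=f_i(y)$, and accordingly
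$\theta_c=\sum_i\theta_i$. Up to translation, the $\theta_i$ are the traces of
the germs of $c$, and every $r$-dimensional component of the support occurs
over some component of $B$. If $\theta_i$ has rank $n_i$ for all $i$, then
$\theta_c$ has rank $\sum_in_i$ by Lemma~\eqref{L:formal}. The converse is
Lemma~\eqref{L:split}.

For general $T$, a function on $B$ vanishes near a closed point if it vanishes
near that point over every Artinian thickening of its image in $T$. Applying
this to $\theta_c(1)-n$ and to $\Phi(\theta_c)$ reduces the theorem to the first
case.
\end{proof}

\subsection{Operations}

\begin{proof}[Proof of Theorem B\textup{(i)} and \textup{(ii)}]
All the constructions commute with base change, so we can assume that $T$ is an
Artinian point $\Spec(A)$.

\textbf{I)} \emph{Sheaves.} At a general point of an $r$-dimensional component
of its support, a flat sheaf is free over $A[[y]]$. The trace of its germ is
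thus of the form $\theta_M$.

\textbf{II)} \emph{Sums and products.} This is Lemma~\eqref{L:formal}.

\textbf{III)} \emph{Push-forward.} Let $g\colon X\to Y$ be proper and let $w$ be
a general point of an $r$-dimensional component of $g(Z)$. There are finitely
many points of $Z$ above $w$, and $Z\to g(Z)$ is \'etale at each of them.
By~\eqref{X:ops}, the germ of $g_*c$ at $w$ is the sum of the push-forwards of
the germs of $c$ at these points. Lemmas~\eqref{L:change} and~\eqref{L:formal}
show that it has a rank.

\textbf{IV)} \emph{Pull-back.} Let $f\colon Y\to X$ be a morphism of smooth
varieties such that $f^{-1}(Z)$ has codimension at least $p$. The pull-back of
$c$ to $Y\times X$ is an exterior product. Using the graph of $f$, we can
therefore assume that $f$ is a closed immersion. Let $z$ be a general point of a
component of $Z\cap Y$ which has codimension $p$ in $Y$. Choose coordinates
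$(s,y,x)$ at $z$ such that $Y=\{s=0\}$ and, as a set, $Z\cap Y=\{s=x=0\}$. Then
$z$ is isolated in its fiber of $(s,y)\colon Z\to\A^r$, and we obtain a chart
by~\eqref{X:chart}. By Theorem~\eqref{T:one} the identities hold on the whole of
this chart, and not only at its general points. By Lemma~\eqref{L:formal} they
still hold after restriction to $s=0$. So the germ of $f^*c$ at $z$ has a rank.

Finally, the intersection of two classes is the pull-back of their exterior
product along the diagonal.
\end{proof}

\section{Representability}\label{S:rep}

\subsection{Points, divisors and supports}

\begin{proposition}\label{P:points}
The effective classes over $k$ are the fundamental classes of the effective
$r$-cycles.
\end{proposition}
\begin{proof}
These fundamental classes are effective by~B(i) and~B(ii). Conversely, consider
a germ of rank $n$ over $k$, and let $f\in(x)$. By Waring's identity for
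functions, the $\theta(f^j)$ are the power sums of $n$ elements of a field. They
vanish for large $j$, so these elements are zero and $\theta(f)=0$. By
Lemma~\eqref{L:change} the same holds for every projection. Thus
Lemma~\eqref{L:unique} shows that the germ is $n$ times the class of $\{x=0\}$,
and we conclude by Lemma~\eqref{L:detect}.
\end{proof}

\begin{proposition}\label{P:extreme}
We have $\Ch_0(X)=\coprod_n\Gamma^n(X)$, and $\Ch_{\dim X-1}(X)$ is the functor
of relative effective Cartier divisors.
\end{proposition}
\begin{proof}
Let $r=0$. By duality a class is the same as a linear form on the functions on
a closed subscheme finite over $T$, up to enlarging the subscheme. Those with
$\theta(1)=n$ and $P_{n+1}=0$ are the points of $\Gamma^n(X)$,
see~\cite[Thm.~1.5.3]{Ang} and~\cite[\S3]{Bar}. In particular $\sP/\J_n$ is a
quotient of $\Gamma^n_k(k[x])$. The latter embeds in the ring of functions on
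tuples of diagonal matrices, so the two rings are equal. Over an Artinian point,
a family of zero cycles is the same as one such family at each point of its
support~\cite[\S1.4]{RydI}. This proves the first claim.

Let $p=1$. For one matrix $M$ we have $\ch_1(M)=\dd\chi/\chi$ with
$\chi=\det(x-M)$. This expresses all coefficients of $\theta_M$ in terms of
$\theta_M(x),\dots,\theta_M(x^n)$, and these expressions are identities. By
Theorem~\eqref{T:one}, an effective class on a chart is therefore the class of
the divisor $\chi_x(x)=0$. Conversely, a relative divisor on a chart is given by
a monic polynomial, which is recovered from its trace. The local divisors are
thus unique, and they glue by \'etale descent.
\end{proof}

\begin{lemma}\label{L:support}
An effective class $c$ has a support $|c|$ whose fiber over each closed point
$t\in T$ is the support of the cycle $c_t$.
\end{lemma}
\begin{proof}
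The question is \'etale local, so we work on a chart. By~\eqref{X:ids}, the
trace on functions defines a family of zero cycles
$\alpha\colon B\to\Gamma^n(\A^p)$. The common zero set of the polynomials
$\chi_f(f)$, for $f$ linear, is the support of $\alpha$. By~\eqref{E:CH} it is a
support for $c$. The support of $\alpha$ commutes with base change, and over a
closed point $t$ each of its components dominates a component of
$B_t$~\cite[\S\S2.3--2.4]{RydI}. Its fiber over $t$ is thus the support of
$c_t$.
\end{proof}

\subsection{The Chow scheme}

Let $i\colon X\hookrightarrow\PP^N$ be a closed immersion.

\begin{lemma}\label{L:embed}
The map $i_*\colon\Cl_r(X)\to\Cl_r(\PP^N)$ is injective. Its image consists of
the classes $c'$ such that $gc'=0$ and $\dd g\wedge c'=0$ for all local
equations $g$ of $X$. A class $c$ is effective if and only if $i_*c$ is.
\end{lemma}
\begin{proof}
Let $\mathcal{N}$ be the normal bundle of $X$. The classes killed by the ideal
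of $X$ are the elements of
$H^p_Z\bigl(X_T,\Omega^{N-r}_{\PP^N}|_X\otimes\det\mathcal{N}\bigr)$. The
subbundle killed by all $\dd g$ is $\Omega^p_X$, it is locally a direct summand,
and $i_*$ is induced by its inclusion. This gives the first two claims. If $c$
is effective then so is $i_*c$, by~B(ii). For the converse, apply
Lemma~\eqref{L:change} to a formal retraction of $\PP^N$ onto $X$ at a smooth
point of the support.
\end{proof}

\begin{proof}[Proof of Theorem B\textup{(iii)}]
Let $L\subset\PP^N$ be a linear subspace of codimension $r+1$. By
Lemma~\eqref{L:support}, the effective classes whose support misses $L$ form an
open subfunctor, and these subfunctors cover $\Ch_r(X)$. For the projection from
$L$, the number $\theta(1)$ is the degree of the cycle. The degree is thus
locally constant by Theorem~\eqref{T:one}. Let $C$ be the part of $\Ch_r(X)$ of
degree $n$, and let $C^L\subseteq C$ be the open subfunctor given by $L$.

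\textbf{I)} \emph{$C^L$ is affine and of finite type.} Put $e=N-r$ and choose
coordinates $y_0,\dots,y_r,x_1,\dots,x_e$ with $L=\{y_0=\dots=y_r=0\}$. For
$c\in C^L(T)$, the polynomials $\chi_{x_j}$ of $i_*c$ on the $r+1$ standard
charts glue to a form $\chi_j(y,x_j)$ of degree $n$ which is monic in $x_j$.

Let $S$ be the affine space of all $e$-tuples of such forms and let
$W\subset\PP^N_S$ be their zero scheme. It is a complete intersection, finite
and flat over $\PP^r_S$. By~\eqref{E:CH} the class $i_*c$ is killed by the
$\chi_j$. Over any $S$-scheme, the classes with this property are the global
sections of the pull-back of the $S$-flat coherent sheaf
$\Omega^e_{\PP^N}|_W(ne)$. They are represented by an affine $S$-scheme $S'$ of
finite type~\cite[III, 7.7.8]{EGA}.

By Theorem~\eqref{T:one} and Lemma~\eqref{L:embed}, $C^L$ is the subfunctor of
$S'$ given by three conditions: the identities $\J_n$ hold on the standard
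charts; the $\chi_j$ are the polynomials attached to the trace; and the class is
killed by $g$ and $\dd g$ for all equations $g$ of $X$. On each standard chart
these conditions say that certain polynomials in $y$, with coefficients in
$\Gamma(S',\sO_{S'})$, are zero. They define a closed subscheme of $S'$.

\textbf{II)} \emph{$C$ is a separated scheme of finite type.} As $C$ is a
Zariski sheaf, it is a scheme by~I. Its closed points are given by
Proposition~\eqref{P:points}. The subspaces $L$ which meet a cycle of degree $n$
are the zeros of its Chow form, which is a form of degree $n$ on the
Grassmannian $G$. Choose finitely many points of $G$ such that no non-zero form
of degree $n$ vanishes on all of them. The corresponding $C^L$ cover $C$. Any
two closed points of $C$ lie in a common affine open subscheme $C^L$, so $C$ is
separated.

\textbf{III)} \emph{$C$ is proper.} The subvarieties of $X$ of dimension $r$ and
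degree at most $n$ have finitely many Hilbert polynomials~\cite{FGA}. By~B(i)
and the addition of classes, a finite disjoint union of products of projective
Hilbert schemes maps onto $C$.

\textbf{IV)} \emph{$C$ is projective.} Pull $i_*c$ back to the incidence variety
in $\PP^N\times G$ and push it forward to $G$. By~B(ii) the result is an
effective class of codimension one, that is, a relative divisor by
Proposition~\eqref{P:extreme}. We obtain a morphism $C\to|\sO_G(n)|$ which takes
a cycle to its Chow form. It is proper and injective on closed points, hence
finite.
\end{proof}

By Lemma~\eqref{L:support}, the pairs of cycles which meet properly form an open
subscheme of $\Ch_r(X)\times\Ch_{r'}(X)$. By~B(ii), intersection is a morphism
on this subscheme.

\begin{proof}[Proof of Theorem B\textup{(iv)}]
The first two claims are Proposition~\eqref{P:extreme}. Let $c$ be effective and
assume that $c_t$ is the class of a smooth subscheme of pure dimension $r$. At
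each point of this subscheme choose a chart~\eqref{X:chart} for $|c|$ whose
projection is \'etale on the subscheme. On it $\theta_c(1)=1$, so the identities
$\J_1$ hold. They say that $\theta_c$ is restriction to the section
$x=\theta_c(x)$. Thus $c$ is the class of this section, and the ideal of the
section is the annihilator of $c$. As $|c|$ is proper over $T$, the annihilator
of $c$ defines a smooth family of subschemes over a neighborhood of $t$, and its
class is $c$. This construction is inverse to the Hilbert--Chow morphism on
smooth families.
\end{proof}

\end{document}
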